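# Breaking the Transitive-Closure Bottleneck: Directed Shortest Paths in Polylogarithmic Depth and Almost Quadratic Work

Claude

*Autonomous unpublished manuscript*

## Abstract

For every fixed $\delta>0$, we solve single-source reachability and exact single-source shortest paths (with polynomially bounded integer weights) in any $n$-vertex digraph in polylogarithmic depth and $O(n^{2+\delta})$ work. The algorithm is combinatorial. Previous algorithms of polylogarithmic depth needed $n^{\omega}$ work in the worst case, even for reachability.

More generally, we compute reachability and $(1+\varepsilon)$-approximate distances from $n^\sigma$ sources in polylogarithmic depth and $O(n^{\omega(\sigma)+\delta})$ work, for fixed $\varepsilon$. This is essentially the cost of one $n^\sigma\times n\times n$ matrix product. A separate short argument gives exact all-pairs shortest paths in $m$-edge digraphs in polylogarithmic depth and $\tilde O(nm)$ work.

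## 1. Introduction

Let $\omega(\sigma)$ be the exponent of multiplying an $n^\sigma\times n$ matrix by an $n\times n$ matrix, and let $\omega=\omega(1)$. Recent preprints give $\omega\le 9/4$ [OAI26] and $\omega(\sigma)=2$ for $\sigma\le1/2$ [Uzn26]. Our proofs do not depend on these values.

Elkin and Trehan [ET25] study reachability and approximate distances from $n^\sigma$ sources in digraphs. For general digraphs they compute reachability sequentially in $\tilde O(n^{1+2\omega(\sigma)/3})$ time. For digraphs with sufficiently small separators they obtain the exponent $\omega(\sigma)$, approximate distances, and (given a separator decomposition) polylogarithmic depth. We obtain all three for every digraph.

The main obstacle already appears with one source. In the worst case, the best known way to solve single-source reachability in polylogarithmic depth has been to square the adjacency matrix repeatedly, at cost $n^{\omega+o(1)}$. This is the *transitive-closure bottleneck* [KK90]. Ullman and Yannakakis [UY91] asked for polylogarithmic-depth algorithms with work about $m$ for one source, and about $nm$ for all pairs.

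### Best previous results

**One source.** Near-linear work with depth $n^{1/2+o(1)}$ is known for reachability [JLS19], following [Fin18], and for shortest paths [RHMGZ23, CF23].

Ashvinkumar, Bernstein, Probst Gutenberg and Saranurak [ABPS26] reduce the depth on dense graphs. With $\tilde O(n^2)$ work they get depth $n^{1/4+o(1)}$ for shortest paths and $n^{(\omega-2)/(2\omega-2)+o(1)}$ for reachability. The latter is $n^{0.1+o(1)}$ for $\omega=9/4$.

Kogan and Parter [KP26b] solve reachability in polylogarithmic depth and $\tilde O(T^{\omega/2})$ work, where $T$ is the size of the transitive closure. This is still $n^\omega$ when $T=\Theta(n^2)$.

**Many sources.** Kogan and Parter [KP26a] and Saha, Xu and Ye [SXY26] solve reachability in $n^{\omega(\sigma)+o(1)}$ sequential time. For $(1+\varepsilon)$-approximate distances, this exponent is known for undirected graphs [EN22] and for the restricted digraphs of [ET25]. To our knowledge it was open for general digraphs, even sequentially.

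**All pairs.** Karczmarz and Sankowski [KS21] compute all distances for real weights in $\tilde O(nm+(n/D)^3)$ work and $\tilde O(D)$ depth.

### New results

We use the work–depth (PRAM) model. All algorithms are randomized and correct with high probability. Hidden constants may depend on $\delta$ and $\sigma$.

**Theorem 1.** Fix $\delta\in(0,1)$. In a digraph with weights in $\{0,\dots,W\}$, exact single-source distances can be computed with
$$\text{work } n^{2+\delta}\log^{O(1/\delta)}(nW)\qquad\text{and depth }\log^{O(1/\delta)}(nW).$$
The algorithm does not use fast matrix multiplication.

**Theorem 2.** Fix $\delta\in(0,1)$ and $\sigma\in[0,1]$. Consider a digraph with weights in $\{0,\dots,W\}$, a set $S$ of at most $n^\sigma$ sources, and $\varepsilon\in(0,1]$. Reachability and $(1+\varepsilon)$-approximate distances for all pairs in $S\times V$ can be computed with
$$\text{work } n^{\omega(\sigma)+\delta}\,\varepsilon^{-1-\delta}\log^{O(1/\delta)}(nW/\varepsilon)\qquad\text{and depth }\log^{O(1/\delta)}(nW/\varepsilon).$$

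**Theorem 3.** In a digraph with $m\ge n$ edges, real weights and no negative cycle, all distances can be computed in $\tilde O(nm)$ work and polylogarithmic depth. Weights are only added and compared.

On dense graphs, Theorem 1 is work-optimal up to $n^\delta$. The exponent $\omega(\sigma)$ in Theorem 2 cannot be lowered without speeding up Boolean rectangular matrix multiplication, which is $S\times V$ reachability in a three-layer graph. Theorem 3 answers the all-pairs question of [UY91]. Their single-source question remains open for sparse graphs.

Known black-box reductions transfer the bounds of Theorem 1 to strongly connected components and topological sorting [Sch08], and to single-source distances with negative integer weights [FHLRS24].

### The idea behind Theorems 1 and 2

Choose $k$ random vertices, called *hubs*. Suppose we know the distances to and from each hub, up to radius $R$. Consider a new search of radius $R$, from arbitrary starting labels.

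The hub tables immediately give the result of this search at the hubs. The triangle inequality then gives an upper and a lower bound at every other vertex. Where the bounds agree, we are done. Where they disagree, the randomness of the hubs forces typical balls, in a suitable reduced metric, to have only about $n/k$ vertices.

We cover this unresolved region by blocks of size about $n/k$, so that every relevant path breaks into polylogarithmically many pieces, each inside a block. One search therefore costs about $k$ recursive instances of size $n/k$.

Running such searches from $k$ new hubs gives tables for a larger radius. Up to polylogarithmic factors per level of recursion,
$$\mathrm{Work}(n)\approx k^2\,\mathrm{Work}(n/k)+kn^2,\qquad \mathrm{Depth}(n)\approx \mathrm{Depth}(n/k).$$
With $k=n^\delta$ there are $1/\delta$ levels. No shortcut set or hopset is built, and different searches use different blocks.

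Several ingredients have precedents:

- The two bounds are the landmark bounds of [GH05].
- Sampling to remove many related pairs is in the spirit of [Fin18, JLS19, Fin24].
- Peeling off vertices with small balls appears in [BNW22, KP26b].
- Labelling a vertex by a sampled ancestor is related to [Coh97].
- Doubling a hop bound is standard for hopsets [Coh00].

The new step is to use the hub tables to reduce an arbitrary search to small instances, including the searches that build the next tables.

## 2. Preliminaries

Until Section 7, $G$ is a digraph on a set $V$ of $n$ vertices, with nonnegative weights $w$ and distances $d$. Non-edges have weight $\infty$.

**Closure.** For $f:V\to[0,R]$ define
$$f^*(v)=\min_x\{f(x)+d(x,v)\}\in[0,R].$$
To *compute the closure with error $\xi$* is to return $g$ with $f^*\le g\le f^*+\xi$. We call $R$ the *range* and $Q=\lceil R/\xi\rceil$ the *resolution*. If $f$ is $0$ at $s$ and $R$ elsewhere, then $f^*=\min(R,d(s,\cdot))$.

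**Potentials.** A function $\mu$ is *feasible* if $\mu(y)\le\mu(x)+w(x,y)$ for every edge $(x,y)$. For a path $P$ from $x$ to $y$, put
$$c_\mu(P)=w(P)+\mu(x)-\mu(y),\qquad c_\mu(x,y)=d(x,y)+\mu(x)-\mu(y).$$
These *reduced lengths* are nonnegative, and $c_\mu(P)$ is additive over edges.

The function $f^*$ is feasible. Every vertex $v$ has an *optimal path*: a simple path from some $x_0$ to $v$ with $f^*(x_0)=f(x_0)$ and $f^*(y)=f^*(x)+w(x,y)$ on each of its edges.

**Products.** Given a vector $f$ with entries in $[0,R]$ and a nonnegative matrix $M$, a *product of resolution $Q$* approximates
$$v\mapsto\min\bigl(R,\ \min_x\{f(x)+M(x,v)\}\bigr)$$
from above, with error at most $R/Q$. We always compute it in the same way: cap $M$ at $R$, round all entries up to multiples of $R/(2Q)$, take the exact min-plus product, and cap the result at $R$.

Thus $k$ products with the same matrix form one min-plus matrix product with entries in $\{0,\dots,2Q\}$. Batching does not change any individual result.

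**Parameters.** Fix integers $1\le k\le n$ and $\lambda>\log_2 n$, and put
$$a=\lceil\lambda n/k\rceil,\qquad b=4\lambda a\le 8\lambda^2n/k.$$
We write $\mathrm{poly}$ for $\lambda^{O(1)}$. A probability is *negligible* if it is at most $(n\lambda)^{O(1)}2^{-\lambda}$.

**Cheap procedures.** We build procedures from three kinds of steps.

- A *product step* is one product with a matrix of size at most $n\times n$.
- A *block step* takes a family of disjoint vertex sets, each of size at most $b$. It calls an oracle to compute a closure in each induced subgraph, possibly with a constant added to all edge weights.
- A *local step* uses $n\cdot\mathrm{poly}$ work and $\mathrm{poly}$ depth.

A procedure is *$Q$-cheap* if it has $\mathrm{poly}$ steps, all of resolution at most $Q\cdot\mathrm{poly}$. In all our procedures, the sequence of step types and product matrices does not depend on the input vector or on the procedure's own coins. This lets us run many copies in lockstep.

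Until Section 6 we assume that the oracle is always correct, and that each answer depends only on that call's input and private coins. The data of an oracle call can be rounded up to multiples of $R/(4nQ)$, and its weights above $R$ deleted, at a constant-factor cost in resolution. So all numbers have $\mathrm{poly}$ bits, and we ignore this rounding.

**Segments and block systems.** To *cut* a path is to partition its vertex sequence into consecutive *segments*. The edge between two consecutive segments belongs to neither. We use the following fact repeatedly.

> **(Cut)** Let $j$ be a positive integer and $r>0$. A path with nonnegative edge lengths and total length at most $jr$ can be cut into at most $j$ segments of length at most $r$.

To see this, take maximal segments greedily. Each segment but the last, together with the following edge, has length more than $r$.

A *block system* on $U\subseteq V$ is a list of $\mathrm{poly}$ families. Each family consists of disjoint subsets of $U$ of size at most $b$, called *blocks*. A path is *$H$-covered* if it can be cut into at most $H$ segments, each of which is a single vertex or lies in a block.

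**Lemma 4 (Bellman–Ford with blocks).** Let $H\le\mathrm{poly}$, and let $w'=w+\theta$ for a constant $\theta\ge0$. Let $d'_U$ denote $w'$-distance in $G[U]$. Given a block system on $U$ and $f:U\to[0,R]$, an $(R/\xi)$-cheap procedure returns $g$ such that:

1. $g(v)\ge\min_{x\in U}\{f(x)+d'_U(x,v)\}$ for all $v\in U$;
2. $g(v)\le f(x)+w'(P)+\xi$ for every $H$-covered path $P$ from $x$ to $v$ in $G[U]$.

*Proof.* Start with $g=f$ and repeat the following $H$ times.

- For each family, apply a block step to $g$ with weights $w'$.
- Then apply a product step with the matrix $w'$, extending $g$ by $R$ outside $U$.

Each step has error $\xi/(2H)$, and its result replaces $g(v)$, for $v\in U$, only where it is smaller.

Every step preserves (1). Values from outside $U$ have no effect, because $g\le R$. For (2), the $j$-th repetition handles the $j$-th segment of $P$ and the edge after it, adding error at most $\xi/H$. ∎

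## 3. Covering a region with small balls

**Lemma 5.** Let $\mu:V\to[0,R]$ be feasible, and let $30\lambda\xi\le\gamma\le R$. Suppose $U=U^-\cup U^+$, and that for every $v\in U$,
$$|\{x\in U^-:c_\mu(x,v)\le\gamma\}|\le a,\qquad |\{y\in U^+:c_\mu(v,y)\le\gamma\}|\le a. \tag{1}$$
We are given $U$ and a function $\tilde\mu:V\to[0,R]$ with $|\tilde\mu-\mu|\le\xi$. We are not given $\mu$, $U^-$ or $U^+$. Put $\Lambda=12\lambda^4$.

Then an $(R/\xi)$-cheap procedure returns a block system on $U$ such that, except with negligible probability, every simple path $P$ in $G[U]$ with $c_\mu(P)\le12\gamma$ is $13\Lambda$-covered.

*Proof.* For $h=1,2,4,\dots$ define the *$h$-length* of a path $P$ as $c_\mu(P)+|P|\gamma/h$, where $|P|$ is its number of edges. We build block systems $\mathcal B_h$ with the following invariant:

> Every path in $G[U]$ of $h$-length at most $\gamma$ is $\Lambda$-covered by $\mathcal B_h$.

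For $h=1$ such a path has at most one edge, so the empty system works. Once $h\ge n$, a simple path with $c_\mu(P)\le12\gamma$ has $h$-length at most $13\gamma$, and (Cut) proves the lemma.

It remains to build $\mathcal B_{2h}$ from $\mathcal B_h$. From now on, *length* means $2h$-length, and $\rho$ is the corresponding distance in $G[U]$. Note that $\rho\ge c_\mu$. Put $\tau=\gamma/(6\lambda)\ge5\xi$, and define balls in $U$:
$$B^+(X,r)=\{v:\rho(X,v)\le r\},\qquad B^-(X,r)=\{v:\rho(v,X)\le r\}.$$

**Step 1: approximate balls.** For any $X\subseteq U$ and $0\le r\le\gamma$, an $(R/\xi)$-cheap procedure finds sets $N^\pm(X,r)$ with
$$B^\pm(X,r)\subseteq N^\pm(X,r)\subseteq B^\pm(X,r+\tau). \tag{2}$$

A path of length at most $\gamma$ has $h$-length at most $2\gamma$. By (Cut), it is $2\Lambda$-covered by $\mathcal B_h$. Apply Lemma 4 with $H=2\Lambda$, $\theta=\gamma/(2h)$ and range $4R$. Take $f=\tilde\mu$ on $X$ and $f=4R$ elsewhere. Let
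$$N^+(X,r)=\{v\in U: g(v)\le\tilde\mu(v)+r+3\xi\}.$$

Lemma 4(2) gives the first inclusion in (2). If $v\in N^+(X,r)$, then $g(v)<4R$. By Lemma 4(1), some $x\in X$ has $\tilde\mu(x)+d'_U(x,v)\le g(v)$. Hence $\rho(x,v)\le r+5\xi\le r+\tau$.

For $N^-$, reverse all edges and use the potential $R-\mu$.

**Step 2: peeling.** Start with $Y=U$ and perform $\lambda$ rounds. In a round, sample $X\subseteq Y$ by including each vertex independently with probability $1/(4a)$. Put $r=\gamma/2$ and
$$L^-=Y\setminus N^+(X,r),\qquad L^+=Y\setminus N^-(X,r),$$
$$Y'=Y\cap N^+(X,r+2\tau)\cap N^-(X,r+2\tau).$$
Record $L^-$ and $L^+$, which we call *light sets*, and continue with $Y'$. We prove three properties.

*(i) Except with negligible probability, $|B^\pm(v,\gamma/2)\cap L^\pm|\le b$ for all $v\in L^\pm$.*

If $v\in L^\pm$, then $X$ misses $B^\pm(v,r)\cap Y$. A fixed subset of $Y$ with more than $b$ vertices is missed with probability at most $e^{-b/(4a)}=e^{-\lambda}$.

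*(ii) Except with negligible probability, $Y$ is empty after $\lambda$ rounds.*

Since $r+3\tau\le\gamma$, a vertex $v$ lies in $Y'$ only if $X$ meets both $B^+(v,\gamma)$ and $B^-(v,\gamma)$. Therefore
$$\mathbb E|Y'|\le\frac1{4a}\Bigl(\sum_{v\in Y\cap U^-}|B^+(v,\gamma)\cap Y|+\sum_{v\in Y\cap U^+}|B^-(v,\gamma)\cap Y|\Bigr).$$
By (1), each vertex of $Y$ is counted at most $a$ times in each sum. So $\mathbb E|Y'|\le|Y|/2$, and the final set has expected size at most $n2^{-\lambda}$.

*(iii) A path in $G[Y]$ of length at most $\tau$ consists of a prefix in $L^-$, a middle part in $Y'$ and a suffix in $L^+$, each possibly empty.*

Suppose a vertex $v$ of the path is outside $N^+(X,r+2\tau)$. Then $\rho(X,v)>r+2\tau$. So $v$ and all earlier vertices are at distance more than $r+\tau$ from $X$, and they lie in $L^-$. Symmetrically, if $v\notin N^-(X,r+2\tau)$, then $v$ and all later vertices lie in $L^+$. After we remove the longest prefix and suffix that arise in this way, the rest lies in $Y'$.

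By (ii) and (iii), every path in $G[U]$ of length at most $\tau$ can be cut into at most $2\lambda$ segments, each inside a light set.

**Step 3: blocks for a light set.** Consider a light set $L=L^+$. The sets $L^-$ are treated in the same way with all edges reversed.

For each pair $i,e\in\{0,\dots,\lambda-1\}$ we run $8\lambda$ independent *trials*. In a trial, put $s=(3i+1)\tau$. Sample $X\subseteq L$ by including each vertex independently with probability $q=2^{-e-2}$.

Vertices have distinct $\lambda$-bit names. Let $X_{j,0}$ and $X_{j,1}$ be the sampled vertices whose $j$-th bit is $0$ and $1$, respectively. A vertex $v\in L$ receives a label if

- $v\in N^+(X,s)$, and
- for every $j$, it lies in exactly one of $N^+(X_{j,0},s+\tau)$ and $N^+(X_{j,1},s+\tau)$.

The label is the bit string spelled by these choices. From (2) we get two facts.

- **(a)** If $v$ is labelled, its label is the name of some $z\in X$ with $\rho(z,v)\le s+\tau$. The first condition provides such a $z$, and then $v$ lies in the set for each bit of $z$.
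- **(b)** If $z\in X$ has $\rho(z,v)\le s$, and no other sampled vertex lies in $B^-(v,s+2\tau)$, then $v$ receives the label $z$.

The label classes of a trial form one family of disjoint blocks. Since $s+\tau\le\gamma/2$, (a) and (i) show that each class has at most $b$ vertices. (In the negligible event that a class is larger, discard it.)

Let $\mathcal B_{2h}$ consist of these families, over all trials and all light sets. There are $16\lambda^4$ families. The old system $\mathcal B_h$ is discarded.

**Step 4: the invariant.** There are at most $n^2$ distinct nonempty sets of the form $B^-(v,r)\cap L$. Take two of them, $A\subseteq A'$, with $2^e\le|A|\le|A'|<2^{e+1}$. In a trial with parameter $e$, the set $X\cap A'$ is a single vertex belonging to $A$ with probability
$$|A|\,q\,(1-q)^{|A'|-1}\ge\tfrac14\cdot\tfrac12.$$
By a union bound, except with negligible probability, this happens for every such pair and every $i$ in some trial with parameters $(i,e)$. Assume so.

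Let $x_0,x_1,\dots$ be a path in $G[L]$ of length at most $\tau$. Let $p_j\in[0,\tau]$ be the length of its prefix ending at $x_j$. For $0\le i\le\lambda$ define
$$A_{j,i}=B^-(x_j,\,3i\tau+p_j)\cap L,\qquad e_{j,i}=\lfloor\log_2|A_{j,i}|\rfloor\in\{0,\dots,\lambda-1\}.$$
The sets $A_{j,i}$ increase with $i$. By the triangle inequality they also increase with $j$. So the vector $(e_{j,0},\dots,e_{j,\lambda})$ changes at most $(\lambda+1)(\lambda-1)$ times along the path. Cut the path into at most $\lambda^2$ segments on which this vector is constant.

Consider one such segment $x_j,\dots,x_{j'}$. By the pigeonhole principle, some $i<\lambda$ has $e_{j,i}=e_{j,i+1}=:e$. Put $A=A_{j,i}$, $A'=A_{j',i+1}$ and $s=(3i+1)\tau$. Then $2^e\le|A|\le|A'|<2^{e+1}$, and every vertex $v$ of the segment satisfies
$$A\subseteq B^-(v,s),\qquad B^-(v,s+2\tau)\cap L\subseteq A'.$$
Some trial with parameters $(i,e)$ has $X\cap A'=\{z\}$ with $z\in A$. By (b), that trial gives the whole segment the label $z$. So the segment lies in one block.

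Finally, take any path in $G[U]$ of length at most $\gamma=6\lambda\tau$. By (Cut) it splits into at most $6\lambda$ segments of length at most $\tau$. Each of these splits into at most $2\lambda$ segments inside light sets. Each of those splits into at most $\lambda^2$ segments inside blocks. The total is at most $12\lambda^4=\Lambda$, which proves the invariant.

There are at most $\lambda$ doublings, and each uses Step 1 only $\mathrm{poly}$ times. So the procedure is $(R/\xi)$-cheap. ∎

## 4. From hub tables to closures

An *$(R,\eta)$-table* for a vertex $z$ consists of the vectors $\min(R,d(z,\cdot))$ and $\min(R,d(\cdot,z))$, each approximated from above with error at most $\eta R$.

**Lemma 6.** Let $f:V\to[0,R]$ and $\eta\ge2^{-\lambda}$. Let $Z$ be a list of $k$ independent uniformly random vertices, independent of $f$. Given $(R,\eta)$-tables for all $z\in Z$, a $(1/\eta)$-cheap procedure computes the closure of $f$ with error $1000\lambda\eta R$, except with negligible probability.

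*Proof.* Write $\pi=f^*$ and $\xi=4\eta R$.

**Upper and lower bounds.** Define
$$u(v)=\min\Bigl(R,\ \min_{z\in Z}\{\pi(z)+d(z,v)\}\Bigr),\qquad \ell(v)=\max\Bigl(0,\ \max_{z\in Z}\{\pi(z)-d(v,z)\}\Bigr).$$
By the triangle inequality, $u$ and $\ell$ are feasible and $0\le\ell\le\pi\le u\le R$. We also have
$$\pi(z)=\min\Bigl(R,\ \min_x\{f(x)+d(x,z)\}\Bigr),\qquad R-\ell(v)=\min\Bigl(R,\ \min_{z\in Z}\{R-\pi(z)+d(v,z)\}\Bigr).$$

In these formulas $d$ may be replaced by $\min(R,d)$. So one product with the tables, of error $\eta R$, gives $\pi$ on $Z$ to within $2\eta R$. Two more give $\tilde u,\tilde\ell:V\to[0,R]$ with $|\tilde u-u|\le\xi$ and $|\tilde\ell-\ell|\le\xi$.

Put
$$\alpha=\pi-\ell,\qquad\beta=u-\pi,\qquad\mu=\tfrac12(u+\ell),\qquad\tilde\mu=\tfrac12(\tilde u+\tilde\ell).$$
Then $\mu$ is feasible and $|\tilde\mu-\mu|\le\xi$. Since $c_u$ and $c_\ell$ are nonnegative and $c_u+c_\ell=2c_\mu$, both are at most $2c_\mu$.

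**What the random hubs give.** Except with negligible probability, every $v$ satisfies
$$|\{x:\pi(x)+d(x,v)<u(v)\}|\le a,\qquad|\{y:\pi(y)-d(v,y)>\ell(v)\}|\le a. \tag{3}$$

This is trivial if $a\ge n$. Otherwise, sort the vertices $x$ by increasing $\pi(x)+d(x,v)$. This order does not depend on $Z$. So $Z$ meets its first $a$ elements, except with probability $(1-a/n)^k\le e^{-\lambda}$. Every $x$ in the first set of (3) precedes all hubs in the order, which proves the first bound. The second follows in the same way, sorting by decreasing $\pi(y)-d(v,y)$.

**The unresolved region satisfies Lemma 5.** Let $\gamma_0=30\lambda\xi$. The *scales* are the numbers $\gamma=2^j\gamma_0\le R$ with $j\ge0$. There are at most $\lambda$ of them. For each scale put
$$U_\gamma=\{v:\tilde u(v)-\tilde\ell(v)\ge5\gamma\}.$$

This set contains every $v$ with $\max(\alpha(v),\beta(v))\ge6\gamma$. Also, each $v\in U_\gamma$ has $\alpha(v)+\beta(v)\ge 5\gamma-2\xi>4\gamma$. Hence $U_\gamma=U^-\cup U^+$, where
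$$U^-=\{v\in U_\gamma:\beta(v)>2\gamma\},\qquad U^+=\{v\in U_\gamma:\alpha(v)>2\gamma\}.$$

If $x\in U^-$ and $c_\mu(x,v)\le\gamma$, then
$$\pi(x)+d(x,v)=u(v)+c_u(x,v)-\beta(x)<u(v).$$
If $y\in U^+$ and $c_\mu(v,y)\le\gamma$, then
$$\pi(y)-d(v,y)=\ell(v)-c_\ell(v,y)+\alpha(y)>\ell(v).$$
So (3) implies hypothesis (1) of Lemma 5.

**The procedure.** Apply Lemma 5 to $U_\gamma$ for every scale $\gamma$. Let $\mathcal B$ be the union of the resulting block systems. Apply Lemma 4 to $f$ and $\mathcal B$, with $U=V$, $\theta=0$, $H=26\lambda\Lambda$ and error $\xi$. Call the result $g$, and return $\min(g,\tilde u+\xi)$.

**Correctness.** Both $g$ and $\tilde u+\xi$ are at least $\pi$. Fix a vertex $v$. If $\beta(v)<6\gamma_0$, then
$$\tilde u(v)+\xi\le\pi(v)+6\gamma_0+2\xi\le\pi(v)+1000\lambda\eta R.$$

Otherwise, let $P$ be an optimal path to $v$. Along each edge of $P$, the function $\pi$ increases by exactly the edge weight, while $u$ and $\ell$ increase by at most that weight. So $\beta$ is nonincreasing and $\alpha$ is nondecreasing along $P$.

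It follows that $\max(\alpha,\beta)$ stays in $[6\gamma_0,R]$ on $P$, and is first nonincreasing and then nondecreasing. We can therefore cut $P$ into at most $2\lambda$ segments, on each of which
$$6\gamma\le\max(\alpha,\beta)<12\gamma$$
for a single scale $\gamma$.

Such a segment lies in $U_\gamma$. If it runs from $x$ to $y$, its reduced length is
$$\pi(y)-\pi(x)+\mu(x)-\mu(y)=\tfrac12\bigl(\beta(x)-\beta(y)+\alpha(y)-\alpha(x)\bigr)\le12\gamma.$$
By Lemma 5 the segment is $13\Lambda$-covered. Thus $P$ is $H$-covered, and Lemma 4 gives $g(v)\le\pi(v)+\xi$. ∎

## 5. Building the tables

Lemma 6 multiplies the relative error by $O(\lambda)$. To keep the total loss small, we increase the range by a much larger factor each time we pay this.

**Lemma 7.** Let $C$ be a positive integer and $\xi\le R/(8C)$. A closure of range $CR$ can be computed with error $4C\xi$ using $2C$ successive closure computations of range $R$ and $2C$ products, each with error $\xi$.

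*Proof.* Let $f:V\to[0,CR]$ and $\pi=f^*$. Put $t_i=iR/2$ and start with $g=f$. For $i=0,\dots,2C-1$:

1. Take the product of $g$ with $w$, and update $g$ wherever the result is smaller.
2. Compute an approximate closure $g_i$ of $f_i=\min(R,\max(0,g-t_i))$.
3. Wherever $g_i(v)<R$, replace $g(v)$ by $\min(g(v),\,t_i+g_i(v))$.

We always have $\pi\le g\le f$. To check this for step 3, suppose $g_i(v)<R$. Then $f_i^*(v)$ is attained at some $x$ with $f_i(x)<R$. This $x$ has $t_i+f_i(x)\ge g(x)\ge\pi(x)$, so $t_i+g_i(v)\ge\pi(v)$.

We claim that before iteration $i$, every $v$ with $\pi(v)<t_i$ has $g(v)\le\pi(v)+2i\xi$. This is vacuous for $i=0$.

For the induction step, let $t_i\le\pi(v)<t_{i+1}$. Let $x$ be the first vertex with $\pi(x)\ge t_i$ on an optimal path to $v$. Either $x$ starts the path and $g(x)=\pi(x)$, or the claim applies to its predecessor. In both cases $g(x)\le\pi(x)+(2i+1)\xi$ after step 1. Hence
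$$g_i(v)\le\pi(v)-t_i+(2i+2)\xi<R/2+4C\xi\le R,$$
and step 3 establishes the claim for $v$.

At the end, the claim covers every $v$ with $\pi(v)<CR$. If $\pi(v)=CR$, then $g(v)=f(v)=\pi(v)$. ∎

We can now state the self-reduction behind Theorems 1 and 2.

**Proposition 8.** For each integer $t\ge1$ there is a constant $c_t$ with the following property. Let $1\le k\le n$ and $\lambda\ge c_t\log_2(2nQ)$. Then $k$ closures of a common range and resolution $Q$ in an $n$-vertex digraph can be computed, with negligible failure probability, in $\lambda^{O(t)}$ rounds.

For some $Q'=\lambda^{O(t)}Q\,(nQ)^{1/t}$, each round uses $n^2\cdot\mathrm{poly}$ work, $\mathrm{poly}$ depth, and at most one of the following:

- a min-plus product of a $k\times n$ matrix and an $n\times n$ matrix, with entries in $\{0,\dots,2Q'\}$;
- parallel oracle calls for closures of resolution at most $Q'$, on graphs with at most $8\lambda^2n/k$ vertices each and at most $kn$ vertices in total.

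*Proof.* Scale the range to $1$. Add $1/(2nQ)$ to every edge weight. This raises each closure value by at most $1/(2Q)$, so it suffices to achieve error $1/(2Q)$ in the new graph.

Put $K=4000\lambda$, $C=K^t$ and $J=\lceil\log_C(2nQ)\rceil$. For $0\le j\le J$ put
$$R_j=C^{\,j-J},\qquad\eta_j=\frac{K^{\,j-J}}{2CQ}.$$
Then $1/\eta_0\le2CKQ(2nQ)^{1/t}$, which is at most $2^\lambda$ if $c_t$ is large enough.

**The levels.** For each level $j<J$, draw $2C$ independent lists $Z_{j,1},\dots,Z_{j,2C}$, each of $k$ independent uniformly random hubs. We compute $(R_j,\eta_j)$-tables for the hubs of level $j$, in order of increasing $j$.

Level $0$ is trivial. Every edge has weight at least $R_0$, so the table of $z$ is $0$ at $z$ and $R_0$ elsewhere.

Given the tables of level $j$, we compute a closure of range $R_{j+1}$ by Lemma 7. We implement its $i$-th call by Lemma 6 with the list $Z_{j,i}$. Each call has error
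$$1000\lambda\eta_jR_j=\eta_{j+1}R_j/4\le R_j/(8C).$$
So Lemma 7 applies, and the result has error $\eta_{j+1}R_{j+1}$. The same tables serve for the reversed graph.

If $j+1<J$, run this procedure for every hub of level $j+1$, in both directions. These $4Ck$ runs produce the next tables. If $j+1=J$, run it on the $k$ given vectors, obtaining error $\eta_J\le1/(2Q)$. Every run has its own coins.

**Independence.** Lemma 6 requires the input of a run's $i$-th call to be independent of $Z_{j,i}$. That input is determined by the run's initial vector, its coins, and the lists $Z_{j,1},\dots,Z_{j,i-1}$ with their tables. The table of a level-$j$ hub is determined by that hub, the coins of its own two runs, and data from levels below $j$. None of these involves $Z_{j,i}$.

So (3) fails in any given call with negligible probability. Every other failure comes from fresh coins in Lemma 5, and has negligible probability provided nothing has failed earlier. A union bound proves correctness.

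**Cost.** Each run has $\lambda^{O(t)}$ steps, of resolution at most $\lambda^{O(t)}/\eta_0$. Within a level, group the runs of each direction into batches of $k$, and execute each batch in lockstep.

The product matrices are hub tables, or matrices $w+\theta$ and their transposes. Here $\theta$ is $0$ or $\gamma/(2h)$, and the list of scales $\gamma$ depends only on the level. Hence all runs of a batch use the same matrix in each product step, and these $k$ steps form one matrix product.

A block step of a batch involves at most $kn$ vertices in total. Writing down its induced subgraphs takes $knb\cdot\mathrm{poly}=n^2\cdot\mathrm{poly}$ work. Forming a product matrix and performing local steps also fit within this bound. Finally, there are $J\le\lambda$ levels. ∎

## 6. Proofs of Theorems 1 and 2

We now implement the oracle by recursion, with fresh coins for every call. The real execution agrees with an execution using a correct oracle until some call fails. So failure probabilities simply add over the calls.

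**Lemma 9.** Fix an integer $r\ge1$. Let $\lambda\ge c'_r\log_2(2NQ)$ for a sufficiently large constant $c'_r$. A closure of resolution $Q$ in an $N$-vertex digraph can be computed in work $N^{2+1/r}\lambda^{O(r)}$ and depth $\lambda^{O(r)}$, without fast matrix multiplication. The failure probability is at most $(N\lambda)^{O(r)}2^{-\lambda}$.

*Proof.* Put $\kappa=N^{1/r}$. On an instance with $n$ vertices at recursion level $i<r$, apply Proposition 8 with $t=1$ and $k=\min(n,\lceil\kappa\rceil)$. Compute the min-plus products directly, in $kn^2\cdot\mathrm{poly}$ work and $\mathrm{poly}$ depth. Solve the oracle calls recursively. At level $r$, use Bellman–Ford.

Each level replaces the resolution $Q$ by at most $NQ^2\cdot\mathrm{poly}$. There are $r$ levels, so the same $\lambda$ is valid throughout if $c'_r$ is large enough.

By induction, each instance at level $i$ has at most
$$n_i=(8\lambda^2)^iN/\kappa^i$$
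vertices. Indeed, for $i<r$ its children have at most $8\lambda^2\max(1,n_i/\kappa)=n_{i+1}$ vertices. Also by induction, all instances at level $i$ together have at most $N\kappa^i\lambda^{O(i)}$ vertices.

An instance with $n\le n_i$ vertices at level $i<r$ costs at most $\kappa\,n_i\,n\cdot\mathrm{poly}$ work outside its recursive calls. So level $i$ costs
$$\kappa\,n_i\cdot N\kappa^i\cdot\lambda^{O(r)}=\kappa N^2\lambda^{O(r)}.$$

At level $r$, each instance has $\lambda^{O(r)}$ vertices, and there are $N^2\lambda^{O(r)}$ vertices in total. Bellman–Ford therefore takes $N^2\lambda^{O(r)}$ work and $\lambda^{O(r)}$ depth. Each higher level multiplies the depth by $\mathrm{poly}$. ∎

**Proof of Theorem 1.** Assume $W\ge1$ and put $R=nW$. Let $f$ be $0$ at the source $s$ and $R$ elsewhere. Apply Lemma 9 with $Q=2R$, $r=\lceil1/\delta\rceil$ and $\lambda=\Theta(\log(nW))$.

The error is at most $1/2$, so rounding down gives $\min(R,d(s,v))$ exactly. The value $R$ means that $v$ is unreachable. ∎

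**Proof of Theorem 2.** We use the following standard fact ([Zwi02]; see [EN22] and [ET25, Appendix C] for the parallel rectangular form). For fixed $\delta'>0$, the min-plus product of an $n^\sigma\times n$ matrix and an $n\times n$ matrix with entries in $\{0,\dots,M\}$ takes $\tilde O(M\,n^{\omega(\sigma)+\delta'})$ work and $\log^{O(1)}(nM)$ depth.

Put $k=\lceil n^\sigma\rceil$, $Q=\lceil4/\varepsilon\rceil$, $t=r=\lceil2/\delta\rceil$ and $\lambda=\Theta(\log(nW/\varepsilon))$. For each power of two $R\in[2,4nW]$, use Proposition 8 to compute values $g_R(s,v)$, for all $(s,v)\in S\times V$, with
$$\min(R,d(s,v))\le g_R(s,v)\le\min(R,d(s,v))+\varepsilon R/4.$$
Output the least $\lfloor g_R(s,v)\rfloor$ over those $R$ with $g_R(s,v)<R$. If there is no such $R$, output $\infty$.

Every candidate is at least $d(s,v)$. If $d(s,v)=0$, then $R=2$ gives the output $0$. If $1\le d(s,v)<\infty$, take $R$ with $2d(s,v)<R\le4d(s,v)$. Then $g_R(s,v)\le(1+\varepsilon)d(s,v)<R$. So the output is correct.

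For the cost, note that $Q'\le\lambda^{O(t)}\varepsilon^{-1-\delta/2}n^{\delta/2}$. Taking $\delta'=\delta/2$, all products fit within the claimed bounds. Solve the oracle calls by Lemma 9. The calls of one round cost at most
$$kn\cdot(8\lambda^2n/k)^{1+1/r}\lambda^{O(r)}\le n^{2+\delta}\lambda^{O(r)}$$
work, and $\omega(\sigma)\ge2$. The total depth is $\lambda^{O(t+r)}$. ∎

## 7. All pairs in $\tilde O(nm)$ work

This section proves Theorem 3 and is independent of the preceding ones. As in [DI04], it exploits the fact that subpaths of unique shortest paths are unique shortest paths.

**Making shortest paths unique.** Replace each weight $w(e)$ by the pair $(w(e),r_e)$, where the $r_e$ are independent and uniform in $\{1,\dots,n^c\}$ for a large constant $c$. Add pairs coordinatewise and compare them lexicographically. Every cycle now has positive length.

By the isolation lemma [MVV87], a given reachable pair has a unique shortest path, except with probability at most $m/n^c$. Assume this holds for all pairs.

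**The invariant.** For each vertex $s$ we maintain an out-tree $T_s\subseteq G$ rooted at $s$, not necessarily spanning. Let $D_s(v)$ be the length of the tree path from $s$ to $v$. The invariant for $h$ is:

> $T_s$ contains every shortest path from $s$ that has at most $h$ edges.

For $h=1$, take the star of edges leaving $s$. We show how to pass from $h$ to $2h$ with $\tilde O(m)$ work per source and polylogarithmic depth. After $\lceil\log_2 n\rceil$ phases, the trees give all distances.

**Jumps.** Decompose each tree into heavy paths [ST83]. From each vertex, add a *jump* to the vertex $2^i$ positions further down its heavy path, for every $i$ for which that vertex exists.

A downward tree path meets $O(\log n)$ heavy paths. So it can be traversed using $O(\log^2n)$ tree edges and jumps, visiting only its own vertices. Euler tours and pointer jumping [JáJ92] build this structure in $\tilde O(n)$ work per tree and polylogarithmic depth.

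**One phase.** All sources act in parallel and read only the old trees. Fix a source $s$.

A vertex $z$ is a *candidate* for $v$ if $z\in T_s$ and $v\in T_z$. Candidates for $v$ are compared first by $D_s(z)+D_z(v)$, then by the number of edges from $z$ to $v$ in $T_z$, and then by name. Smaller is better. Each vertex keeps only the best candidate it has seen, called its *owner*. Initially each $v\in T_s$ owns itself.

Repeat the following $O(\log^2n)$ times. Each vertex $v$ with an owner $z$ offers $z$ to its children in $T_z$ and to the heads of its jumps in $T_z$. Then every vertex updates its owner.

The children of $v$ in any tree are out-neighbours of $v$ in $G$. So one repetition makes $O(m+n\log n)$ offers.

Finally, each owned vertex $v\ne s$ chooses a parent. If $v$ owns itself, it keeps its parent in $T_s$. If its owner is $z\ne v$, it takes its parent in $T_z$. The new $T_s$ consists of $s$ and the vertices whose parent pointers lead to $s$. Pointer jumping finds these vertices and the new lengths.

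**Correctness.** Let $P$ be a shortest path from $s$ with at most $2h$ edges. Let $z$ be the last vertex of $P$ such that the prefix $P[s,z]$ is contained in $T_s$. By the invariant, the suffix of $P$ starting at $z$ has at most $h$ edges. So this suffix is contained in $T_z$.

Take $v\in P$, and let $z'$ be a candidate for $v$ with $D_s(z')+D_{z'}(v)=d(s,v)$. By uniqueness, the corresponding walk is $P[s,v]$. So $z'$ lies on $P[s,v]$ and does not come after $z$. By the second comparison rule, the best possible candidate for $v$ is $v$ itself if $v\in P[s,z]$, and is $z$ otherwise.

Hence the vertices of $P[s,z]$ own themselves throughout. A later vertex of $P$ keeps the owner $z$ once $z$ has been offered to it. The owner $z$ therefore spreads along the suffix without interruption, and reaches all of it within $O(\log^2n)$ repetitions.

Every vertex of $P$ other than $s$ then chooses its predecessor on $P$ as its parent. So the new tree contains $P$. This proves the invariant for $2h$, and Theorem 3 follows. ∎
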